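\documentclass{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\cl}{\mathit{class}}
\newcommand{\load}{\mathit{load}}
\newcommand{\ex}{\mathit{ex}}
\newcommand{\Ot}{\tilde{O}}

\title{Dynamic Min-cuts and Shortest Cycles in Planar Graphs in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
We give a deterministic fully dynamic algorithm that maintains the exact minimum cut and the exact shortest cycle of an undirected plane graph with arbitrary positive weights in polylogarithmic amortized time per update.
The best previous bound, due to Łącki and Sankowski (ESA'11), was $\Ot(n^{5/6})$.
The improvement comes from combining tree packings with two new tools: a dynamic thin forest and a low degree clustering of a changing spanning tree.
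\end{abstract}

\section{Introduction}
This paper is about maintaining the {\it minimum cut} and the {\it shortest cycle} of an undirected weighted planar graph, while its edges are inserted and deleted. Both values are to be known exactly. The minimal cuts of a connected plane graph are the cycles of its dual, so one algorithm serves both problems. We describe it in terms of cycles.

In general graphs, exact dynamic algorithms deal with the unweighted case. Thorup~\cite{thorup-07} maintains minimum cuts of polylogarithmic size in $\Ot(\sqrt{n})$ time per update. El-Hayek, Henzinger and Li~\cite{elhayek-26} handle somewhat larger cuts in $n^{o(1)}$ time, and Kenneth-Mordoch and Krauthgamer~\cite{kenneth-26} maintain arbitrary edge connectivity in $\Ot(n^{12/13})$ time. Weights change the problem, because a single update can then move the answer by any amount. Nanongkai and Saranurak (see~\cite{goranci-16}) have shown that an exact algorithm for weighted graphs with $O(n^{1-\epsilon})$ update time and $O(n^{2-\epsilon})$ query time would contradict the online matrix-vector conjecture.

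For weighted planar graphs, Chalermsook {\it et al.}~\cite{chalermsook-04} gave a static $O(n\log^2 n)$ time algorithm. This was improved to $O(n \log n \log\log n)$ by Italiano {\it et al.}~\cite{italiano-11} and to $O(n\log\log n)$ by Łącki and Sankowski~\cite{lacki-11}. The last paper also contains the first dynamic algorithm, which needs $\Ot(n^{5/6})$ time per operation. As far as we know, this bound has not been improved since 2011. Karczmarz~\cite{karczmarz-21} maintains a $(1+\epsilon)$-approximation of the shortest cycle, even in planar digraphs, in $\Ot(n^{2/3}\log (W)/\epsilon)$ amortized time for weights in $[1,W]$.

Both of these dynamic algorithms are built on exact dynamic distance oracles, and that approach has a limit. Abboud and Dahlgaard~\cite{abboud-16} proved that a planar distance oracle with $O(n^{1/2-\epsilon})$ time per operation would give a truly subcubic algorithm for all-pairs shortest paths, and would also contradict the online matrix-vector conjecture. The picture for minimum $st$-cuts is similar. The best exact bound is $\Ot(n^{2/3})$~\cite{italiano-11}, and the recent $n^{o(1)}$ time algorithm of Filtser {\it et al.}~\cite{filtser-26} is approximate.

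We show that the global problems face no such barrier. Our algorithm maintains the exact minimum cut and the exact shortest cycle in $\log^{O(1)} n$ amortized time per update, and answers queries in constant time (Theorem~\ref{theorem-main}). It is deterministic, its running time does not depend on the weights, and it supports the same updates as~\cite{lacki-11}, namely those that respect the embedding. Unlike the bound of~\cite{lacki-11}, ours is amortized. The exponent of the logarithm is large and we have not tried to optimize it.

We follow the plan of Karger's static algorithm~\cite{karger-00}, translated to cycles: replace the weights by small integers, pack a few spanning trees, and find for each tree the best cycle with at most two non-tree edges. Thorup and Karger~\cite{thorup-karger-00} made the packing dynamic. Our contribution is to do the same for the other two steps.

For the last step, we maintain a hierarchy of clusters of a changing spanning tree, in which every cluster is adjacent to only $O(\log^2 n)$ others. This strengthens the topology trees of Frederickson~\cite{frederickson-85}, where only adjacency through tree edges is bounded. Static contraction sequences of this kind were studied by Bonnet {\it et al.}~\cite{bonnet-22}. For the first step, we maintain a {\it thin} forest, that is, one which every short cycle leaves only $O(\log n)$ times, and we round the weights along it. The idea of obtaining such a forest by cutting long paths of degree two vertices is taken from the static construction of Oveis Gharan and Saberi~\cite{gharan-11}, who build on work of Goddyn.

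Section~\ref{section-preliminaries} fixes the model and lists the known tools. Section~\ref{section-packing} recalls the algorithm of Thorup and Karger in the form we need. Cycles with two non-tree edges are the subject of Section~\ref{section-two-chords}. In Section~\ref{section-main} we construct the thin forest and prove the main result. Two routine implementation matters are left to the appendix.

\section{Preliminaries}
\label{section-preliminaries}
We write $w(e)$ for the length of an edge $e$, and extend functions on edges to subgraphs by summation. The length of the shortest cycle in the current graph $G$ is denoted by $g$. For a graph $H$ with $k$ connected components, let $\nu(H)=|E(H)|-|V(H)|+k$. Logarithms are binary, unless written as $\ln$.

\paragraph{Dynamic Plane Graphs}
The input graph has positive real weights and never has more than $n$ vertices or edges. We assume that $n$ exceeds a suitable constant. The embedding is given by the cyclic order of edges around each vertex. An update either deletes an edge, or inserts an edge at given positions in these orders, provided that the embedding stays planar. An inserted edge always counts as a new one. We start with no edges, and $U$ denotes the number of updates. Arithmetic operations, comparisons, rounding down and computing $\lceil \log w\rceil$ take constant time.

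\paragraph{Simplifying Assumptions}
It is enough to maintain the shortest cycle in a simple planar graph $G$ with a fixed vertex set, degrees at most $3$, nonnegative lengths and no cycle of length zero. Both problems reduce to this one with a constant overhead in the size and in the number of updates (see Appendix~\ref{appendix-reduction}). From now on $G$ is such a graph. Its embedding is not used by the algorithm.

\paragraph{Euler's Formula}
We use planarity through the bound of $3|V|$ on the number of edges of a simple planar graph, and through the following fact.

\begin{lemma}
\label{lemma-euler}
Let $H$ be a planar graph with nonnegative lengths $w$, in which every cycle has length at least $\lambda$. Then $\lambda\,\nu(H)\le 2w(H)$.
\end{lemma}
\begin{proof}
A drawing of $H$ has $\nu(H)$ bounded faces. The boundary of each of them contains a cycle, and an edge lies on at most two boundaries.\qed
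\end{proof}

\paragraph{Spanning Forests}
If $T$ is a spanning forest of $G$, the $\nu(G)$ edges outside $T$ are called {\it chords}. An {\it elementary change} of the pair $(G,T)$ is one of the following: inserting or deleting a chord; inserting or deleting a bridge of $G$, which necessarily belongs to $T$; a {\it swap}, in which a chord enters $T$ and another edge of its fundamental cycle becomes a chord. We use the result of Holm {\it et al.}~\cite{holm-01}.

\begin{theorem}
\label{theorem-msf}
The minimum spanning forest of a graph with totally ordered edges can be maintained deterministically in $O(\log^4 n)$ amortized time per insertion or deletion. Each update amounts to at most two elementary changes.
\end{theorem}

\paragraph{Top Trees}
The top trees of Alstrup {\it et al.}~\cite{alstrup-05} represent each tree of a dynamic forest by a binary tree of height $O(\log n)$. Its leaves are the edges, and each node is a subtree that meets the remaining edges in at most two {\it boundary} vertices. A link or a cut takes $O(\log n)$ time and replaces $O(\log n)$ nodes, while all other nodes keep their children. Within the same time one can find the length or the longest edge of a path, or a centroid of a tree with weighted vertices.

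\begin{lemma}
\label{lemma-segments}
For some integer $h=O(\log n)$, we can maintain a laminar family of paths of a dynamic forest, called {\em segments}, with the following properties. Every edge is a segment, and every other segment is the concatenation of two segments, its {\em halves}. Every edge lies in at most $h$ segments. Every path is an edge-disjoint union of at most $h$ segments. A link or a cut replaces $O(\log n)$ segments, and the others keep their halves.
\end{lemma}
\begin{proof}
Take the single edges and, for each node with two boundary vertices, the path between them. Only the claim about a path $P$ needs an argument. There are $O(\log n)$ nodes that contain an end of $P$ as a non-boundary vertex. So there are $O(\log n)$ maximal nodes without this property, and they cover all but at most two edges of the tree. If such a node shares an edge with $P$, it meets $P$ exactly in the path between its boundary vertices.\qed
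\end{proof}

\section{Thorup and Karger Algorithm}
\label{section-packing}
Thorup and Karger~\cite{thorup-karger-00} maintain a sequence of spanning forests, each chosen greedily with respect to the previous ones. The analysis is the usual one for multiplicative weights~\cite{young-95}. We need a version for cycles, in which the edges are also divided into priority classes, so we include the proofs.

Suppose that each edge $e$ has a {\it class} $\cl(e)$, which is an integer or $-\infty$, and an integer {\it multiplicity} $x(e)\ge 0$. Algorithm~\ref{alg-packing} defines spanning forests $T_1,\ldots,T_\tau$. Here $\load_j(e)$ is the number of forests among $T_1,\ldots,T_j$ in which $e$ is a chord. If $x(e)=0$, the ratio $\load_j(e)/x(e)$ is taken to be $\infty$.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\Procedure{Packing}{$G$, $\cl$, $x$, $\tau$}
\For{$j=0,\ldots,\tau-1$}
\State{order the edges by increasing class, then by decreasing $\load_j(e)/x(e)$, then by fixed identifiers}
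\State{scan the edges in this order, adding each to $T_{j+1}$ unless it closes a cycle}
\EndFor
\EndProcedure
\end{algorithmic}
\caption{Greedy packing of $\tau$ spanning forests}
\label{alg-packing}
\end{algorithm}

\paragraph{Quality of the Packing}
For an integer $b$, let $G_{\le b}$ consist of the edges of class at most $b$. Let $x_b(e)=x(e)$ if $\cl(e)=b$, and $x_b(e)=0$ otherwise.

\begin{lemma}
\label{lemma-quality}
Let $\Lambda>0$ and assume that $x_b(C)\ge 0.98\Lambda$ for every cycle $C$ of $G_{\le b}$. Let $C^*$ be a cycle of $G_{\le b}$ with $x_b(C^*)\le 1.01\Lambda$. If $\tau\ge \max(1,50\Lambda\ln x_b(G))$, then $C^*$ has at most two chords with respect to some $T_j$.
\end{lemma}
\begin{proof}
Let $E^+$ be the set of edges with $x_b(e)\ge1$. The other edges of $G_{\le b}$ are scanned first and contain no cycle, so they are never chords. For $e\in E^+$ let $y_j(e)=1.1^{\load_j(e)/x(e)}$, and let $\Phi_j=\sum_{e\in E^+}x(e)y_j(e)$.

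Fix $j$. For $s\ge0$, let $H_s$ be obtained from $G_{\le b}$ by removing the edges of $E^+$ with $y_j(e)\le s$. The edges of $H_s$ form a prefix of the order that defines $T_{j+1}$, so exactly $\nu(H_s)$ of them are chords. Lemma~\ref{lemma-euler}, applied with lengths $x_b$, gives
\[
\sum_{e\in E^+\setminus T_{j+1}}y_j(e)=\int_0^\infty \nu(H_s)\,ds\le\frac{2}{0.98\Lambda}\int_0^\infty x_b(H_s)\,ds=\frac{2\Phi_j}{0.98\Lambda}.
\]
Since $1.1^{1/x}\le 1+0.1/x$ for $x\ge1$, we get $\Phi_{j+1}\le(1+\frac{0.2}{0.98\Lambda})\Phi_j$. As $\Phi_0=x_b(G)$, it follows that $\ln\Phi_\tau\le 0.225\,\tau/\Lambda$. Hence every $e\in E^+$ satisfies
\[
\load_\tau(e)\le x(e)\,\frac{\ln\Phi_\tau}{\ln 1.1}\le 2.4\,x(e)\,\frac{\tau}{\Lambda}.
\]
The total load of $C^*$ is therefore less than $3\tau$.\qed
\end{proof}

\paragraph{Updates}
Each forest is kept together with its own copy of $G$.

\begin{lemma}
\label{lemma-recourse}
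After an insertion or a deletion of an edge, the packing can be updated in $O(\tau^2\log^4 n)$ amortized time, using $O(\tau^2)$ elementary changes.
\end{lemma}
\begin{proof}
Let $\load'$ denote the loads in $G+f$, for a new edge $f$. We claim that $\load'_j(e)\ge\load_j(e)$ for all $e\in E(G)$, and use induction on $j$. The only case to check is that $\load'_j(e)=\load_j(e)$ and $e$ is a chord of $T_{j+1}$. Then the ends of $e$ are connected by edges scanned before $e$. Their loads in $G+f$ are not smaller, so they still precede $e$, and $e$ is a chord there as well.

The loads $\load_j$ sum to $j\nu(G)$, and $\nu(G+f)\le\nu(G)+1$. Thus $\load_j$ and $\load'_j$ differ on at most $j$ edges of $G$.

We maintain each forest by Theorem~\ref{theorem-msf} and update them in turn. For $T_{j+1}$, we perform the update itself, and then delete and reinsert the at most $j$ edges whose $\load_j$ has changed. The value $\load_{j+1}$ can change only on these edges and on the $O(j+1)$ edges that have entered or left $T_{j+1}$.\qed
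\end{proof}

\section{Shortest Cycles with Two Chords}
\label{section-two-chords}
This section deals with a single forest of the packing.

\begin{theorem}
\label{theorem-two-chords}
The length of the shortest cycle with at most two chords can be maintained under any $m$ elementary changes of $(G,T)$ in $(n+m)\log^{O(1)}n$ total time.
\end{theorem}

We partition $T$ into clusters, at all scales, so that every cluster has few neighbors. A walk that can leave a cluster only through a chord, and does so at most twice, then has few places to go.

\subsection{Clusters}
Let $L=\lceil\log n\rceil$. Each edge of $T$ gets a {\it rank} in $\{0,\ldots,L\}$, and $S_i$ is the set of edges of rank at least $i$. For $0\le i\le L+1$, the {\it clusters of level $i$} are the trees of $T-S_i$. Clusters of level $0$ are single vertices, and clusters of level $L+1$ span the components of $G$.

The {\it children} of a cluster $X$ of level $i\ge1$ are the clusters of level $i-1$ contained in it. Its {\it neighbors} are the other clusters of level $i$ joined to it by an edge of $G$. The {\it degree} $\deg(X)$ is the number of children plus the number of neighbors. Two clusters of one level are joined by at most one edge of $T$.

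Let $M=8n$ and $D=\lceil 650L\log M\rceil$. After every elementary change we restore two invariants:
\begin{itemize}
\item[(I1)] $|S_i|\le 2^{L-i}$ for every $i$;
\item[(I2)] every cluster has degree at most $D$.
\end{itemize}

A cluster stores its parent, its children, one of its vertices and a dictionary of its neighbors. With each neighbor it stores one connecting edge, which is the edge of $T$ if there is one.

Raising the rank of an edge from $i-1$ to $i$ {\it splits} a cluster $X$ of level $i$ in two. The new records can be computed by scanning the records of the children of $X$. This takes $O(\deg(X)D\log n)$ time if the children have degree $O(D)$. Lowering a rank from $i$ to $i-1$ {\it merges} two clusters of level $i$ with a common parent. If one of them has constant degree, we move its data to the other one in $O(\log n)$ time.

\paragraph{Merging Step}
This step restores (I1).

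\begin{lemma}
\label{lemma-merge}
If $|S_i|\le 2^{L-i}+1$ for all $i$, then (I1) can be restored by at most $L$ merges, each of which involves a cluster of degree at most $32$.
\end{lemma}
\begin{proof}
The bound for $S_0$ always holds. We consider $i=L,\ldots,1$ in this order. Suppose that $s=|S_i|=2^{L-i}+1$. Then $|S_{i+1}|\le s/2$ and $|S_{i-1}|\le2s$.

At most $2s$ clusters of level $i$ are incident to $S_i$, and every other cluster of this level spans a whole component. Clusters are connected, so the neighbor relation is a simple planar graph. Hence the clusters incident to $S_i$ have at most $12s$ neighbors in total. Each of their children is incident to $S_{i-1}$, so they have at most $4s$ children.

There are at least $s/2$ edges of rank exactly $i$. They form a forest on the clusters of level $i$, and so they are incident to more than $s/2$ of them. One of these clusters has degree at most $16s/(s/2)=32$. We lower the rank of an edge of rank $i$ incident to it.\qed
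\end{proof}

To find this cluster, we keep for each level a list of the clusters that have degree at most $32$ and are not the only child of their parent.

\paragraph{Splitting Step}
This step is applied to a cluster that violates (I2).

\begin{lemma}
\label{lemma-split}
Let $X$ be a cluster of level $i$, where $1\le i\le L$, with degree $\Delta>D$. In $O(\Delta\log n)$ time we can find an edge $t$ of $X$ with the following property. After the rank of $t$ is raised to $i$, the two parts of $X$ have degrees at least $k$ and $\Delta-k$, for some $\Delta/4\le k\le\Delta/2$.
\end{lemma}
\begin{proof}
For each child of $X$, put a pebble on one of its vertices. For each neighbor, put a pebble on the end in $X$ of a connecting edge. No vertex gets more than $4$ pebbles. Using a top tree of $T$, find a centroid $v$ with respect to the pebbles. Each of the at most three branches at $v$ has at most $\Delta/2$ pebbles, and the heaviest has $k\ge(\Delta-4)/3\ge\Delta/4$. Let $t$ be the edge from $v$ to this branch. It has pebbles on both sides, so it lies in $X$. After the split, different pebbles in one part still point to different children or neighbors of that part.\qed
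\end{proof}

\subsection{Updates}
An elementary change is first applied as follows.
\begin{itemize}
\item Inserting or deleting a chord does not affect the ranks.
\item If an edge is to leave $T$, we raise its rank to $L$, one level at a time, and then remove it from $T$.
\item An edge that enters $T$ gets rank $L$. In a swap this is done after the other edge has left.
\end{itemize}
Adding or removing an edge of rank $L$ does not alter the clusters of levels $0,\ldots,L$. We recompute, bottom-up, the records of the clusters that contain the ends of the edges involved. Each $S_i$ has grown by at most one edge, so the merging step restores (I1).

Then, as long as (I2) fails, we perform a {\it repair}. We take a cluster of degree more than $D$ on the lowest possible level $i$. By (I1) and the degree bound on $G$, we have $1\le i\le L$. We raise the edge from Lemma~\ref{lemma-split} to rank $i$, one level at a time, and run the merging step. A repair may create new violations, but not too often.

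\begin{lemma}
\label{lemma-clusters}
Over $m$ elementary changes there are $O(n+m)$ repairs and $O((n+m)\log n)$ changes of rank. They take $(n+m)\log^{O(1)}n$ time.
\end{lemma}
\begin{proof}
Let $\varphi(d)=d\log(M/d)$ and $\varphi(0)=0$. On the range $[0,2n]$, which contains all degrees, $\varphi$ is increasing and concave, hence subadditive. Moreover, $\varphi(d)-\varphi(d-1)\le\log M$. Let $\Psi$ be the sum of $\varphi(\deg(X))$ over all clusters of levels $1,\ldots,L$. The degrees on one level sum to $O(n)$, so $0\le\Psi=O(n\log^2n)$ at all times.

A split does not decrease $\Psi$. Indeed, the degrees of the two parts sum to at least the old degree, and no other degree drops.

Consider merging a cluster $X$ of degree at most $32$ into $Y$. The term of $X$ disappears. The degree of $Y$ does not drop, as $Y$ loses one neighbor and gains at least one child. The parent and the other neighbors of $X$ lose at most one unit each. So a merge decreases $\Psi$ by at most $65\log M$, and the whole merging step by at most $D/10$.

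Deleting an edge of $G$ decreases $\Psi$ by at most $2L\log M$. Thus an elementary change, without the repairs, decreases $\Psi$ by $O(\log^2n)$. On the other hand, in a repair of a cluster of degree $\Delta>D$ the splits increase $\Psi$ by at least
\[
\varphi(k)+\varphi(\Delta-k)-\varphi(\Delta)=k\log\frac{\Delta}{k}+(\Delta-k)\log\frac{\Delta}{\Delta-k}\ge\Delta\log\frac43\ge0.4\Delta .
\]
The net increase is at least $0.3\Delta$. It follows that the degrees of all repaired clusters sum to $O((n+m)\log^2n)$, and that there are $O(n+m)$ repairs.

Each repair or elementary change makes at most one split and one merge per level. During the splits, the clusters below the repaired level have degree at most $D+2$, because that level was the lowest violated one. So a repair takes $O((\Delta+LD)D\log n)$ time, and an elementary change takes $O(LD^2\log n)$ time.\qed
\end{proof}

\subsection{Distance Tables}
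We now tabulate walks with few chords, much as Kowalik and Kurowski~\cite{kowalik-06} do for paths with few edges. A {\it portal of level $i$} is an end of an edge of $S_i$. By (I2), a cluster contains at most $D$ portals of its level. We store two kinds of values.
\begin{itemize}
\item For portals $u,v$ of level $i$ and $k\in\{0,1,2\}$, the value $d_i(u,v,k)$ is the length of the shortest walk from $u$ to $v$ in $G-S_i$ that traverses chords at most $k$ times. The finite values $d_i(u,\cdot,\cdot)$ form the {\it row} of $u$.
\item For an edge $t\in T$ of rank $i-1$, the value $c(t)$ is $w(t)$ plus the length of the shortest walk between the ends of $t$ in $G-S_i-t$ that traverses chords at most twice.
\end{itemize}
With each value we store the chords of an optimal walk, with their order and directions. The values $c(t)$ are kept in a heap.

The minimum of the heap is the length of the shortest cycle with at most two chords. Indeed, the walk that defines $c(t)$ contains a path, which forms such a cycle with $t$. Conversely, let $C$ be a cycle with at most two chords. As $G$ is simple, $C$ contains an edge of $T$. If $t$ is such an edge of the highest rank, then $c(t)\le w(C)$.

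A walk in $G-S_i$ moves between clusters of level $i$ only through chords. So all the walks considered above stay within distance two of their first cluster, in the neighbor relation. There are $O(D^2)$ such clusters, and a row has $O(D^3)$ entries.

A row of level $0$ is computed directly in constant time. For $i\ge1$, consider a walk in $G-S_i$ between portals of level $i-1$. It consists of edges of rank $i-1$ and of walks in $G-S_{i-1}$ between such portals. Hence a row of level $i$, or a value $c(t)$ for $t$ of rank $i-1$, is found by one run of Dijkstra's algorithm. Its states are pairs of a portal of level $i-1$ and a number of chords. Its arcs are given by the edges of rank $i-1$ (except $t$, when we compute $c(t)$) and by the rows of level $i-1$. The search reaches $O(D^4)$ states and takes $O(D^7\log n)$ time.

It remains to say which values are recomputed. After an elementary change and its repairs, call an edge {\it changed} if it was inserted, deleted or swapped, or if its rank was modified. Call the ends of these edges {\it touched}. We discard the values that are no longer defined. Then, for $i=0,\ldots,L+1$, we take the clusters of level $i$ within distance two of a cluster with a touched vertex. In these clusters we recompute the rows of level $i$ and the values $c(t)$ for edges of rank $i-1$. This is $O(LD^3)$ searches per touched vertex.

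All other values are still correct. Take a vertex in any other cluster of level $i$, and a walk from it in $G-S_i$ with at most two chords, valid either before or after the change. Its longest prefix without changed edges is valid after the change, so this prefix contains no touched vertex. The prefix is therefore the entire walk. Thus the set of such walks is the same as before, and so is the set of portals they reach. Together with Lemma~\ref{lemma-clusters}, this proves Theorem~\ref{theorem-two-chords}.

\section{A Polylogarithmic Time Algorithm}
\label{section-main}
We are ready to state the main result.

\begin{theorem}
\label{theorem-main}
There is a deterministic algorithm that processes any $U$ updates of a plane graph with positive real weights and at most $n$ vertices and edges in $(n+U)\log^{O(1)}n$ total time. After each update, the value of the minimum cut and the length of the shortest cycle are available in $O(1)$ time. The edges of such a cut or cycle can be listed in $O(\log n)$ time per edge.
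\end{theorem}

To apply Lemma~\ref{lemma-quality} with polylogarithmic $\tau$, we need multiplicities that are nearly proportional to length on every cycle, and that sum to only $\log^{O(1)}n$ on the shortest one. Rounding each edge separately fails, since a cycle may consist of many tiny edges. It is easy, however, to round all paths of one forest with small error. In the cutting step we maintain a forest such that every short cycle consists of a few of its paths. The rounding step produces the multiplicities, and the packing step puts everything together.

\subsection{Cutting Step}
\label{subsection-cutting}
The goal of this step is the following lemma.

\begin{lemma}
\label{lemma-thin}
For some integer $\alpha=O(\log n)$, we can maintain a forest $F\subseteq G$ such that every cycle $C$ of $G$ has at most $\alpha\,w(C)/g$ edges outside $F$. Over $U$ updates, $F$ undergoes $O(U\log^3n)$ links and cuts, and the total time is $(n+U)\log^{O(1)}n$.
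\end{lemma}

\paragraph{Cores}
The {\it core} of a graph $H$ is its largest subgraph with all degrees at least $2$. A {\it branch vertex} of $H$ is a vertex of degree at least $3$ in the core. A {\it thread} is a path of the core, possibly closed, whose ends are branch vertices and whose inner vertices are not. Deleting any edge of a thread removes the whole thread from the core.

The {\it excess} $\ex(H)$ is the sum of $|E|-|V|$ over the components of $H$ that contain a cycle. Equivalently, $2\,\ex(H)$ is the sum of $\deg(v)-2$ over the core, with degrees taken in the core. These two descriptions give the following facts.
\begin{itemize}
\item[(E1)] A new edge increases the excess by one if both its ends lie in components with cycles. Otherwise the excess does not change. Consequently, if $H'\subseteq H$ and $I$ is a set of new edges, then $\ex(H'+I)-\ex(H')\le\ex(H+I)-\ex(H)$.
\item[(E2)] Insertions that increase the excess by $k$ create at most $2k$ branch vertices.
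\item[(E3)] If $H$ has degrees at most $3$, it has $2\,\ex(H)$ branch vertices and $3\,\ex(H)$ threads. Deleting edges from $k$ threads destroys at least $2k/3$ branch vertices, and so decreases the excess by at least $k/3$.
\end{itemize}

\paragraph{Levels and Tokens}
Let $\beta_i=0.95^i n$, and let $K=O(\log n)$ be the first index with $\beta_K<10$. We may assume $K\ge2$. We maintain graphs $G=G_0\supseteq G_1\supseteq\cdots\supseteq G_K$ with $\ex(G_i)\le\beta_i$. For $0\le i<K$, some edges carry {\it tokens of level $i$}, and $G_{i+1}$ is $G_i$ without these edges. The forest $F$ is a spanning forest of $G_K$, maintained by Theorem~\ref{theorem-msf}.

Tokens have to stay far from each other, so we give up a token when a new branch vertex appears near it. This may insert an edge into the next level, where more tokens are lost. With one token per thread, the number of such events could grow by a constant factor per level. We put $K$ tokens on each thread, which brings the factor down to $1+2/K$. The need to keep such a factor close to one is familiar from other hierarchies of periodically rebuilt graphs, e.g.,~\cite{meierhans-25}.

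Each level $i<K$ works in {\it phases}. At the start of a phase, if $\ex(G_i)\le0.9\beta_i$, there are no tokens of level $i$. Otherwise we {\it select} the $\lceil0.3\beta_i\rceil$ longest threads of $G_i$. We view a selected thread of length $\ell$ as a piece of the real line, and divide it into $K$ open {\it intervals} of length $\ell/K$. (Lemma~\ref{lemma-long} shows that $\ell>0$.) In the middle of each interval we place a token, carried by one edge of the thread that contains this point. If $\ex(G_i)\le\beta_i$, then by (E3) the phase starts in both cases with
\begin{equation}
\label{eq-start}
\ex(G_{i+1})\le0.9\beta_i .
\end{equation}

Let $H_i$ consist of all edges that have belonged to $G_i$ at some time in the current phase of level $i$. This graph only grows during the phase, and need not be planar. The {\it gain} $\gamma$ of the phase is the increase of $\ex(H_i)$ since its start. Let $\delta$ be the number of edges deleted from $G$ in the phase. The phase {\it expires} when $\gamma+\delta\ge\beta_i/40$.

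Updates are handled by Algorithm~\ref{alg-cutting}. The update that ends a phase, with the first loop of the algorithm, is counted in that phase. Every phase of level $i+1$ lies within one phase of level $i$. During a phase of level $i$, an edge leaves $G_i$ or $G_{i+1}$ only when it is deleted from $G$. Such an edge stays in $H_i$, and its deletion does not remove its tokens.

\begin{algorithm}[t]
\begin{algorithmic}[1]
\Procedure{Update}{insertion or deletion of an edge}
\State{apply the update to $G=G_0$}
\For{$i=0,\ldots,K-1$}
\State{insert into $H_i$ the edges that have entered $G_i$}
\State{remove each token of level $i$ whose interval contains a branch vertex of $H_i$}
\EndFor
\If{some phase has expired}
\State{let $i$ be the lowest level with an expired phase}
\State{remove all tokens of levels $i,\ldots,K-1$}
\State{start new phases on levels $i,\ldots,K-1$, in this order}
\EndIf
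\EndProcedure
\end{algorithmic}
\caption{Maintaining the tokens}
\label{alg-cutting}
\end{algorithm}

\begin{lemma}
\label{lemma-growth}
In a phase of level $i$ with current gain $\gamma$, the excess of $G_{i+1}$ has increased by at most $(1+2/K)\gamma$ since the start of the phase.
\end{lemma}
\begin{proof}
Let $G_i^\circ$ and $G_{i+1}^\circ$ be the graphs at the start of the phase, and write $H_i=G_i^\circ+I$. Let $Z$ be the set of edges that still carry tokens of level $i$. Then $G_{i+1}\subseteq(G_i^\circ-Z)+I$, and (E1) gives $\ex(G_{i+1})\le\ex(G_i^\circ-Z)+\gamma$.

A vertex lies in at most one interval of level $i$, so by (E2) at most $2\gamma$ tokens were removed. Hence at most $2\gamma/K$ selected threads have lost all their tokens. Delete one edge of each such thread from $G_i^\circ-Z$. Now exactly the selected threads are broken, so the resulting graph has the same core as $G_{i+1}^\circ$. Thus $\ex(G_i^\circ-Z)\le\ex(G_{i+1}^\circ)+2\gamma/K$.\qed
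\end{proof}

By (\ref{eq-start}) and Lemma~\ref{lemma-growth}, as long as the phase of level $i$ has not expired, we have $\ex(G_{i+1})\le0.9\beta_i+2\beta_i/40=\beta_{i+1}$. Also $\ex(G_0)\le n=\beta_0$. We restart from the lowest expired level, so by induction $\ex(G_i)\le\beta_i$ holds whenever a phase of level $i$ starts, and on all levels after each update.

\paragraph{Thinness}
The algorithm does not know $g$, and $g$ may change arbitrarily during a phase. Nevertheless, the selected threads remain long.

\begin{lemma}
\label{lemma-long}
Until its phase expires, a selected thread of length $\ell$ satisfies $g\le 12\ell$.
\end{lemma}
\begin{proof}
Let $k>0.9\beta_i$ be the excess of $G_i$ at the start of the phase. From the $3k$ threads of that time, discard the selected ones and those that have since lost an edge. As $\beta_i\ge10$, we discard at most $0.3\beta_i+1+\beta_i/40\le k/2$ threads. The remaining ones form a subgraph $H$ of the current graph $G$. It has at least $5k/2$ threads on $2k$ endpoints, so $\nu(H)\ge k/2$. None of these threads was selected, so $w(H)\le3k\ell$. By Lemma~\ref{lemma-euler}, $gk/2\le6k\ell$.\qed
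\end{proof}

\begin{lemma}
\label{lemma-far}
After each update, the following holds for every cycle $C$ of $G$. If the edges of $C$ carry at least two tokens, then each part of $C$ between two consecutive tokens has length at least $g/(24K)$.
\end{lemma}
\begin{proof}
Let $P$ be such a part, running from a token $q$ of level $i$ to a token $q'$ of level $j\ge i$. Let $e$ and $e'$ be the edges that carry them. The edges between $e$ and $e'$ carry no tokens, so all edges met by $P$ belong to $G_i\subseteq H_i$.

The edge $e$ lies in the core of $H_i$. So does $e'$, since it was in the core of $G_j\subseteq H_i$ when $q'$ was placed. The edges met by $P$ form either a cycle, or a path whose first and last edges are in the core. In both cases they all lie in the core of $H_i$.

Let $\ell$ be the length of the selected thread of $q$, and suppose that $P$ is shorter than $\ell/(2K)$. As $q$ has not been removed, every vertex in its interval has degree $2$ in the core of $H_i$. So $P$ has to follow the thread, and it ends inside the interval of $q$.

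If $j=i$, this is impossible, because the interval contains no other token of level $i$. If $j>i$, then $q$ already existed when $q'$ was placed, and at that time $G_j\subseteq H_i-e$. Hence $e'$ is in the core of $H_i-e$. But $e'$ is equal to $e$, or joined to it through vertices of degree $2$ in the core, so deleting $e$ removes $e'$ from the core. This is again a contradiction.

Thus $P$ has length at least $\ell/(2K)$, which is at least $g/(24K)$ by Lemma~\ref{lemma-long}.\qed
\end{proof}

Suppose that the edges of a cycle $C$ carry $s$ tokens. By Lemma~\ref{lemma-far} and $w(C)\ge g$, we have $\max(s,1)\le24K\,w(C)/g$. At most $s$ edges of $C$ are outside $G_K$, and the remaining edges form at most $\max(s,1)$ connected pieces. Each piece lies in one component of $G_K$. Such a component has at most $\ex(G_K)+1\le10$ edges outside $F$. So $C$ has at most $11\max(s,1)$ edges outside $F$, and we can take $\alpha=264K$.

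\paragraph{Running Time}
Let $\Gamma_i$ be the total gain of all phases of level $i$. Clearly $\Gamma_0\le U$.

At the end of a phase of level $i+1$, the graph $H_{i+1}$ consists of $G_{i+1}$ and of some edges deleted from $G$ in this phase. So the gain of the phase is at most the net increase of $\ex(G_{i+1})$ plus the number of deletions. We sum this bound over the phases of level $i+1$ inside one phase of level $i$. Restarting level $i+1$ does not alter $G_{i+1}$, so the net increases telescope, and Lemma~\ref{lemma-growth} bounds their sum. Therefore
\[
\Gamma_{i+1}\le(1+2/K)\,\Gamma_i+U .
\]
Since $(1+2/K)^K<8$, we obtain $\Gamma_i\le8KU$ for all $i<K$.

A restart from level $i$ places $O(K\sum_{j\ge i}\beta_j)=O(K\beta_i)$ tokens. This is $O(K(\gamma+\delta))$, where $\gamma$ and $\delta$ refer to the expired phase of level $i$. The number of tokens ever placed is thus $O(K\sum_i(\Gamma_i+U))=O(K^3U)$.

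An edge enters or leaves $G_i$ only when it is inserted or deleted, or when a token is placed or removed. So each $G_i$, and hence also $F$, changes $O(K^3U)$ times. Appendix~\ref{appendix-cores} shows that polylogarithmic time suffices for each change of $G_i$, for each token, and for each of the at most $3\beta_i$ threads examined at the start of a phase. This proves Lemma~\ref{lemma-thin}.

\subsection{Rounding Step}
\label{subsection-rounding}
The right unit for rounding depends on $g$. We cannot afford one structure per possible unit, so we let one structure serve all units that are far apart. Take $h$ from Lemma~\ref{lemma-segments}, applied to $F$, and let
\[
p=\lceil\log(200n)\rceil,\qquad Q=200h(h+1)\alpha=O(\log^3n).
\]
For each {\it offset} $a\in\{0,\ldots,p-1\}$ we define separate classes and multiplicities.

The class of an edge $e$ with $w(e)>0$ is the least integer $b\equiv a\pmod p$ such that $w(e)\le2^b$. Its {\it scaled length} is $z(e)=Qw(e)/2^b\le Q$. An edge of length zero has class $-\infty$ and $z(e)=0$. As before, $z_b$ is equal to $z$ on the edges of class $b$ and to zero elsewhere. The class of a segment is the largest class of its edges.

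Let $P$ be a segment whose halves $P_1$ and $P_2$ have the same finite class $b$. Its {\it carry} is
\[
\lfloor z_b(P)\rfloor-\lfloor z_b(P_1)\rfloor-\lfloor z_b(P_2)\rfloor\in\{0,1\},
\]
and we assign it to a longest edge of $P$, which has class $b$. Other segments have no carry. The multiplicity $x(e)$ is $\lfloor z(e)\rfloor$ plus the carries assigned to $e$. In particular, $x(e)\le Q+h$.

Each segment stores its class $b$, its value $z_b$ and a longest edge. These data and the carry are computed from the halves in constant time. So a link or a cut in $F$ changes $O(\log n)$ multiplicities per offset, and we find them within the same time.

\begin{lemma}
\label{lemma-rounding}
Suppose that $G$ has a cycle. Let $b=\lceil\log g\rceil$ and $\Lambda=Qg/2^b$, and consider the offset $a\equiv b\pmod p$. Then $G_{\le b}$ contains all shortest cycles, and every cycle $C$ of $G_{\le b}$ satisfies
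\[
0.98\,\Lambda\,\frac{w(C)}{g}\le x_b(C)\le1.01\,\Lambda\,\frac{w(C)}{g}.
\]
\end{lemma}
\begin{proof}
The edges of a shortest cycle have length at most $g\le2^b$, which gives the first claim. Note that $2^b<2g$, so $Q/2<\Lambda\le Q$. The edges of class less than $b$ have total length at most $n2^{b-p}\le g/100$. Hence $z_b(C)$ lies between $0.99\Lambda w(C)/g$ and $\Lambda w(C)/g$.

We claim that $|x_b(P)-z_b(P)|\le h$ for every segment $P$ of class at most $b$. If the class is less than $b$, both terms are zero. Otherwise, take the values $\lfloor z_b(e)\rfloor$ for $e\in P$ and the carries of the segments of class $b$ contained in $P$. By induction on the size of $P$, they sum to $\lfloor z_b(P)\rfloor$. Any further contribution to $x_b(P)$ is the carry of a segment that properly contains $P$, and there are at most $h$ of those. This proves the claim. For a single edge outside $F$, the error is less than $1$.

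By Lemma~\ref{lemma-thin}, $C$ consists of $r\le\alpha w(C)/g$ edges outside $F$ and of at most $r$ paths of $F$. Each of these paths is a union of at most $h$ segments. Therefore
\[
|x_b(C)-z_b(C)|\le h(h+1)r\le\frac{Q}{200}\cdot\frac{w(C)}{g}\le\frac{\Lambda}{100}\cdot\frac{w(C)}{g},
\]
and the lemma follows.\qed
\end{proof}

\subsection{Packing Step}
Let $\tau=\lceil50Q\ln(n(Q+h))\rceil=O(\log^4n)$. For each offset we maintain the packing of $\tau$ forests from Section~\ref{section-packing}. A change of a multiplicity is passed to the packing as a deletion followed by an insertion. For each of the $p\tau=O(\log^5n)$ forests we run the algorithm of Theorem~\ref{theorem-two-chords}, using the original lengths $w$. After each update we store the minimum of their answers.

Every finite answer is the length of a cycle of $G$, so the stored value is at least $g$. If $G$ has a cycle, then by Lemma~\ref{lemma-rounding} one of the offsets satisfies the assumptions of Lemma~\ref{lemma-quality}, with any shortest cycle as $C^*$. That cycle has at most two chords in one of the forests. Hence the stored value is exactly $g$.

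By Lemma~\ref{lemma-thin}, there are $O(U\log^4n)$ changes of multiplicities per offset. By Lemma~\ref{lemma-recourse}, they cause $O(p\tau^2U\log^4n)=O(U\log^{13}n)$ elementary changes in all forests together. By Theorem~\ref{theorem-two-chords}, the total time is $(n+U)\log^{O(1)}n$.

To list a shortest cycle, take a forest $T$ and an edge $t$ with $c(t)=g$. The stored chords divide the optimal walk into at most three walks in $T-t$. Replace each of them by the path of $T$ with the same ends. The new walk is not longer and still avoids $t$, so together with $t$ it contains a cycle. The whole closed walk has length $g$, so everything outside this cycle has length zero. We list the edges of positive length on the three paths by repeated longest edge queries, and add those among $t$ and the chords. By Appendix~\ref{appendix-reduction}, they correspond to the edges of a shortest cycle, or of a minimum cut, of the input graph. This completes the proof of Theorem~\ref{theorem-main}.

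\appendix

\section{Reducing the Degrees}
\label{appendix-reduction}
We represent each edge of the input graph by two darts, and let $\rho$ exchange them. The embedding is a permutation $\sigma$ of the darts, whose cycles are the vertices. The permutation $\sigma\rho$ describes in the same way the union of the duals of all components. An update changes each of these two permutations on $O(1)$ darts.

For $\pi\in\{\sigma,\sigma\rho\}$ we build a graph $G_\pi$ with a vertex for each dart. The two darts of an edge $e$ are joined through a new vertex, by two edges of lengths $w(e)$ and $0$. For each cycle of $\pi$, we join every dart $d$ but one to $\pi(d)$ by an edge of length zero. So each vertex of the primal or dual graph is stretched into a path that follows its cyclic order.

The graph $G_\pi$ is planar and simple, has degrees at most $3$, and its edges of length zero form a forest. Contracting this forest gives back the primal or dual graph, apart from isolated vertices. Hence the shortest cycles of the two graphs have the same length and correspond to each other. The $O(n)$ vertices of $G_\pi$ are allocated in advance and reused.

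In an update, we first delete the edges that represent the removed edge, if there is one, and the zero edges from $d$ to $\pi(d)$ for all darts $d$ on which $\pi$ changes. Now $O(1)$ cycles of the new permutation are affected, and each is covered by $O(1)$ paths. We join these paths with $O(1)$ zero edges, and add the representation of the inserted edge, if there is one. The paths are kept in balanced trees, so their ends are found in $O(\log n)$ time. Every intermediate graph is a subgraph of the old or of the new $G_\pi$, and satisfies the simplifying assumptions.

The shortest cycle of the input graph is read from $G_\sigma$. For the minimum cut, we also maintain the number of components by Theorem~\ref{theorem-msf}. If the input graph is disconnected, the answer is $0$. Otherwise it is the length of the shortest cycle in $G_{\sigma\rho}$.

\section{Maintaining the Cores}
\label{appendix-cores}
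For each level $i$ of Section~\ref{subsection-cutting} we store $H_i$ with a spanning forest $F_i$. The forest is maintained by Theorem~\ref{theorem-msf}, with edges ordered by the time they entered $H_i$, so it only grows during a phase. We record the changes of $G_i$, and use the record to make $H_i$ equal to $G_i$ when a phase starts. The cost is charged to these changes.

The forest $F_i$ is kept in top trees. Besides the operations of Section~\ref{section-preliminaries}, they allow us in $O(\log n)$ time to find the $k$-th vertex of a path, to find the vertex $\mathit{meet}(u,v,s)$ common to the three paths between $u$, $v$ and $s$, and to add a number to all labels along a path~\cite{alstrup-05}.

Call the ends of the chords of $F_i$ {\it terminals}. Each node of a top tree counts the chord ends at its non-boundary vertices. The core of $H_i$ consists of the chords and of the paths of $F_i$ between terminals. So an edge of $F_i$ is in the core if and only if there are terminals on both its sides, which we can test in $O(\log n)$ time.

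\paragraph{Listing the Threads}
Only components with at least two chords have threads, and we keep a list of them. They contain at most $2\,\ex(H_i)$ chords in total. At the start of a phase, we descend from the roots of their top trees, opening each node that has a terminal as a non-boundary vertex. We stop at $O(\ex(H_i)\log n)$ nodes. A leaf is kept as an edge. Any other of these nodes is replaced by the path between its boundary vertices, treated as one edge, or dropped if it has only one boundary vertex.

We add the chords and compute the core of this small graph. This gives all threads with their lengths. As $F_i$ is spanning, a thread has at most one chord, so it is described by this chord and at most two paths of $F_i$.

\paragraph{Placing the Tokens}
By binary search along a selected thread, we find the edge that carries a given token, and the first and last vertices of its interval. The tokens of a phase are numbered with positive integers. We add the number of each token to the labels of the vertices in its interval, and subtract it when the phase ends. The intervals are disjoint, so the label of a vertex tells which interval contains it. Each edge counts the tokens it carries.

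\paragraph{Finding Branch Vertices}
Suppose that an edge $uv$ is inserted into $H_i$. By (E1), the excess grows exactly when the trees of $u$ and $v$ both contain terminals. If it does not grow, then by (E2) there are no new branch vertices.

Otherwise, let $u'$ be the first vertex of the old core on the path of $F_i$ from $u$ to a terminal. The core edges form a suffix of this path, so $u'$ is found by binary search. Define $v'$ in the same way. The core grows by the edge $uv$ and by the paths from $u$ to $u'$ and from $v$ to $v'$.

If $u'\ne v'$, then $u'$ and $v'$ are now branch vertices. If $u'=v'$, then $u'$ and $\mathit{meet}(u,v,u')$ are. No other vertex becomes a branch vertex. We read the labels of these vertices and remove the corresponding tokens, if they are still present.

\end{document}
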